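\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\def\SS{{\mathbb S}}
\def\RR{{\mathbb R}}
\def\BB{{\mathbb B}}
\def\KK{{\mathcal K}}
\def\LL{{\mathcal L}}
\def\DD{{\mathcal D}}
\def\EE{{\mathcal E}}
\def\WW{{\mathbf W}}
\def\s{\sigma}
\def\n{\nabla}
\def\ep{\epsilon}
\def\<{\langle}
\def\>{\rangle}
\def\dist{\operatorname{dist}}

\begin{document}

\title[Sharp stability for the $L^p$ Christoffel-Minkowski problem]
{$L^p$ Christoffel-Minkowski problem:\\ sharp stability and potential estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how a convex body in $\RR^{n+1}$ depends on its $k$-th $p$-area measure. For $n\ge3$, $1\le k\le n$ and $p\ge1$, the dependence is H\"older continuous in the L\'evy-Prokhorov distance with exponent $1/\max\{k,n-k\}$, and examples show that this exponent is optimal. No symmetry, smoothness or lower bound of the volume is assumed, and the origin may lie on the boundary. We also bound the difference of two solutions pointwise by a Wolff potential. This extends the Green function bound of the classical Christoffel problem to all $k$ and $p$. The method gives the sharp stability exponent in the Brunn-Minkowski inequality for quermassintegrals, and an exponent of the correct order $1/n$ in Alexandrov's projection theorem.
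\end{abstract}

\maketitle

\section{Introduction}

Prescribing an area measure of a convex body is one of the oldest sources of fully nonlinear elliptic equations. The measure of top order leads to the Minkowski problem and the Monge-Amp\`ere equation. The measure of first order leads to the Christoffel problem, which is linear and was solved by Berg \cite{Be} and Firey \cite{F1} with a Green function. The intermediate measures lead to Hessian equations. Lutwak's theory of $p$-sums \cite{Lu} adds a parameter $p\ge1$ to each of these problems. The subject of this paper is the dependence of the solution on the prescribed measure.

Let $n\ge2$ and $1\le k\le n$. By a convex body we mean a nonempty compact convex set $K\subset\RR^{n+1}$. Its support function is $h_K$, and its $k$-th area measure is $S_k(K)$. We normalize the latter so that, for $u=h_K\in C^2(\SS^n)$,
\[
dS_k(K)=\s_k(W_u)\,dx,\qquad W_u=\n^2u+u\,g_{\SS^n}.
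\]
The number $V(K)=\int h_K\,dS_k(K)$ is a fixed multiple of the intrinsic volume $V_{k+1}(K)$. Given a finite measure $\mu$ on $\SS^n$, the $L^p$ Christoffel-Minkowski problem asks for a convex body $K\ne\{0\}$ with $0\in K$ and
\begin{equation}\label{CM}
dS_k(K)=h_K^{p-1}\,d\mu .
\end{equation}
For $d\mu=f\,dx$, this is the weak form of $\s_k(W_u)=u^{p-1}f$. Two values of $p$ carry an invariance, which we remove once and for all. For $p=1$, solutions are taken with Steiner point at the origin, that is, $\int h_K(x)x\,dx=0$. For $p=k+1$, they are taken with $V(K)=1$.

Under a convexity condition on $f$, solutions were constructed by Guan-Ma \cite{GM} for $p=1$, by Hu-Ma-Shen \cite{HMS} for $p\ge k+1$, and by Guan-Xia \cite{GX} for $1<p<k+1$ and even $f$. Ding-Li-Wu-Ye \cite{DLWY} recently obtained weak solutions without evenness, and variational criteria of solvability for $p=1$ appear in \cite{A1,A2}. Examples in \cite{GX} show that the origin may lie on $\partial K$, so that the equation degenerates. At the end of that paper, Guan and Xia propose to develop, for $k=1$, a potential theory like that of Berg and Firey. They also point out that the equation gives no direct control of the volume when $k<n$.

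Uniqueness goes back to Alexandrov, Fenchel-Jessen and Lutwak. Its quantitative form is much less understood. For $p=1$ and bodies with controlled inradius and circumradius, the body is a H\"older continuous function of the measure. Diskant obtained the exponent $\frac1{n+1}$ for $k=n$, and Schneider \cite{S1} obtained
\[
\frac1{(n+2)\,2^{k-1}}
\]
for general $k$; see \cite[Section 8.5]{S2}. Hug-Schneider \cite{HS} extended these estimates from the total variation norm to the L\'evy-Prokhorov distance $d_P$. For $k=n$, the exponent $\frac1n$ has recently been announced by B\"or\"oczky-Machado-Ramos \cite{BMR}.

We answer two questions about \eqref{CM}.
\begin{enumerate}
\item What is the true modulus of continuity of the map $\mu\mapsto K$?
\item What replaces the Green function bound when the equation is nonlinear?
\end{enumerate}

Write $|\mu|$ for the total mass. Our only assumption on the data is
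\begin{equation}\label{data}
|\mu|\le\Lambda,\qquad \int_{\SS^n}\<x,e\>_+\,d\mu(x)\ge\Lambda^{-1}\quad\hbox{for all }e\in\SS^n .
\end{equation}
Every finite measure that is not concentrated on a closed hemisphere satisfies \eqref{data} for some $\Lambda$. Set
\[
\gamma=\max\{k,\,n-k\}.
\]
Then $\gamma\ge2$ except for $(n,k)=(2,1)$, the case of the Laplacian on $\SS^2$. Let $A^\rho$ denote the open $\rho$-neighborhood of $A\subset\SS^n$.

\begin{theorem}\label{thm1}
Let $p\ge1$ and $\gamma\ge2$. Let $K$ and $L$ solve \eqref{CM} with data $\mu$ and $\nu$ satisfying \eqref{data}. Suppose that $\rho,\delta>0$ and
\begin{equation}\label{prok}
\mu(A)\le\nu(A^\rho)+\delta,\qquad \nu(A)\le\mu(A^\rho)+\delta
\end{equation}
for all Borel sets $A$. Then, with $C$ depending only on $n,p,\Lambda$,
\[
\max_{\SS^n}|h_K-h_L|\le C\big(\rho^{1/2}+\delta^{1/\gamma}\big).
\]
In particular,
\begin{equation}\label{main}
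\max_{\SS^n}|h_K-h_L|\le C\,d_P(\mu,\nu)^{1/\max\{k,\,n-k\}}.
\end{equation}
For every such $n,k,p$, the exponent in \eqref{main} cannot be increased, even if $d_P$ is replaced by the total variation distance.
\end{theorem}

Here $d_P(\mu,\nu)$ is the infimum of all $\delta$ for which \eqref{prok} holds with $\rho=\delta$. In view of \cite{BMR}, the new cases of \eqref{main} are those with $k<n$. For $k<n$, condition \eqref{data} allows bodies of zero volume.

The form with two parameters has a consequence in geometric tomography. Let $\BB$ be the unit ball, and let $\KK(r,R)$ be the class of convex bodies in $R\BB$ that contain a $(k+1)$-dimensional ball of radius $r$.

\begin{corollary}\label{cor}
Let $\gamma\ge2$, and let $K,L\in\KK(r,R)$ be origin-symmetric. Then
\[
\max_{\SS^n}|h_K-h_L|\le C(n,r,R)\,\big\|V_k(K|y^\perp)-V_k(L|y^\perp)\big\|_{L^2(\SS^n,dy)}^{1/(\gamma+n+3)} .
\]
\end{corollary}

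No exponent above $1/\gamma$ is possible here, so the order $1/n$ is correct. For $k=n$ the exponent is $\frac1{2n+3}$. Bourgain-Lindenstrauss \cite{BL} obtained every exponent below $\frac2{(n+1)(n+5)}$, and Campi \cite{Ca} every exponent below $\frac19$ when $n=2$.

On the way to Theorem \ref{thm1} we prove a sharp form of the Brunn-Minkowski inequality for quermassintegrals. The case $k=n$ is due to Diskant \cite{Di}.

\begin{theorem}\label{thm2}
Let $\gamma\ge2$. If $K,L\in\KK(r,R)$ and $V_{k+1}(K)=V_{k+1}(L)$, then
\[
V_{k+1}\Big(\frac{K+L}2\Big)-V_{k+1}(K)\ge c(n,r,R)\min_{a\in\RR^{n+1}}\max_{\SS^n}|h_{K+a}-h_L|^{\gamma+1}.
\]
The exponent $\gamma+1$ cannot be lowered.
\end{theorem}

We turn to the second question. Let $B_t(x)$ be the geodesic ball in $\SS^n$. The Wolff potential of a measure $\lambda$ is
\[
\WW^\lambda(x)=\int_0^{2\pi}\Big(\frac{\lambda(B_t(x))}{t^{n-2k}}\Big)^{\frac1k}\frac{dt}t .
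\]
If $\mu=f_1^k\,\omega$ and $\nu=f_2^k\,\omega$ with $f_1,f_2\ge0$, we write $|\mu^{1/k}-\nu^{1/k}|^k$ for the measure $|f_1-f_2|^k\omega$. It does not depend on the choice of $\omega$.

\begin{theorem}\label{thm3}
Let $p\ge1$ and $1\le k\le n$. Let $K$ and $L$ solve \eqref{CM} with data $\mu$ and $\nu$ satisfying \eqref{data}, and put $\lambda=|\mu^{1/k}-\nu^{1/k}|^k$. Then
\[
|h_K(x)-h_L(x)|\le C(n,p,\Lambda)\,\WW^\lambda(x)\qquad\hbox{for all }x\in\SS^n .
\]
\end{theorem}

For $k=p=1$ this is the bound given by Berg's kernel. In general it shows that the solution is a Lipschitz function of the $k$-th root of the data. Indeed, if $\mu$ and $\nu$ have densities $f$ and $\tilde f$, H\"older's inequality gives
\[
\max_{\SS^n}|h_K-h_L|\le C(n,p,q,\Lambda)\,\|f^{1/k}-\tilde f^{1/k}\|_{L^q}\qquad\hbox{for } q\ge k,\ q>\tfrac n2 .
\]

The proofs rest on estimates for the linearized operator which are uniform over $\KK(r,R)$, although the operator has no uniform ellipticity. The main one is the Poincar\'e inequality in Proposition \ref{poincare}. For $k=n$ it starts from Reilly's formula, as in Kolesnikov-Milman \cite{KM} and Shenfeld-van Handel \cite{SvH}. For $k<n$ we use projections, as Schneider did in \cite{S1}. The point is that the Alexandrov-Fenchel deficit passes to projections, on average, with no loss in the exponent. The number $\gamma$ comes from the energy bound in Proposition \ref{lower}. We also use the potential theory of Trudinger-Wang and Labutin, and the comparison argument in Section \ref{pot} borrows Ko\l odziej's idea \cite{Ko} of an auxiliary solution built from the mass on a level set.

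\section{Preliminaries}

We write $\ell_a(x)=\<a,x\>$, $m=n-k+1$, and $\Gamma_k$ for G\aa rding's cone. The letters $c,C$ denote positive constants depending only on $n,r,R$, or only on $n,p,\Lambda$ when solutions of \eqref{CM} are considered. A body is called smooth if its support function $h$ is $C^\infty$ and $W_h>0$. Every convex body is a limit of smooth bodies that contain it.

The next lemma collects standard facts. Part (2) is from \cite{F2}.

\begin{lemma}[\cite{S2}]\label{facts}
\

{\rm (1)} $S_k(K)$ is weakly continuous in $K$, is locally determined by $h_K$, and annihilates linear functions. Moreover $S_k(K)+S_k(L)\le S_k(K+L)$, the function $V^{1/(k+1)}$ is concave under Minkowski combinations, and
\begin{equation}\label{mink}
\int h_L\,dS_k(K)\ge V(K)^{\frac k{k+1}}V(L)^{\frac1{k+1}},\qquad V(K)\le C_n|S_k(K)|^{\frac{k+1}k}.
\end{equation}

{\rm (2)} If $K\subset R\BB$, then
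\begin{equation}\label{firey}
S_k(K)(B_t(x))\le C_nR^kt^{n-k}.
\end{equation}

{\rm (3)} For $y\in\SS^n$ we have $\int|\ell_y|\,dS_k(K)=c_{n,k}V_k(K|y^\perp)$. Hence, for $K\in\KK(r,R)$,
\begin{equation}\label{nondeg}
\int\ell_a^2\,dS_k(K)\ge c|a|^2 .
\end{equation}
\end{lemma}

Let $M$ be a smooth body with support function $h$. Write $\s_j=\s_j(W_h)$ and $T=(\s_k^{ij}(W_h))$. The tensor $T$ is divergence free, it increases with $W_h$, and
\[
0\le T\le\s_{k-1}I,\qquad \operatorname{tr}T=m\,\s_{k-1}.
\]
The linearized operator is $\LL\phi=T^{ij}(W_\phi)_{ij}$. It satisfies $\LL h=k\s_k$ and $\LL1=m\s_{k-1}$. By G\aa rding's inequality,
\begin{equation}\label{gard}
\LL w\ge k\,\s_k^{1-1/k}\s_k(W_w)^{1/k}\qquad\hbox{if }W_w\in\overline\Gamma_k .
\end{equation}
For Lipschitz functions, put
\[
Q(\phi,\psi)=\int_{\SS^n} m\s_{k-1}\phi\psi-T(\n\phi,\n\psi),\qquad
\DD(\psi)=\int_{\SS^n}T(\n\psi,\n\psi)+\s_{k-1}\psi^2 .
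\]
We write $Q_M$ and $\DD_M$ when the body has to be named. For smooth $\phi$ we have $Q(\phi,\psi)=\int\psi\LL\phi$. If $H>0$ is smooth, integration by parts gives
\begin{equation}\label{ground}
\int\frac{\psi^2}H\LL H-Q(\psi,\psi)=\int H^2\,T\Big(\n\frac\psi H,\n\frac\psi H\Big)\ge0 .
\end{equation}

Up to a positive constant, $Q(\phi,\psi)$ is the mixed volume of $\phi$, $\psi$, $k-1$ copies of $M$ and $n-k$ copies of $\BB$. Let $g$ be the support function of a smooth body. The Alexandrov-Fenchel inequality says that $Q(\phi,\phi)\le0$ whenever $Q(\phi,g)=0$. Therefore
\[
N_g(\phi):=\frac{2Q(\phi,g)^2}{Q(g,g)}-Q(\phi,\phi)\ge0,\qquad Q(\phi,\psi)^2\le N_g(\phi)N_g(\psi).
\]
We abbreviate $N_1$ to $N$. If $M\in\KK(r,R)$, then $Q(1,1)$ and $Q(h,h)=kV(M)$ lie between $c$ and $C$. Since $Q$ is nonnegative on support functions, we get $N_h(1)\le C$, and $N(h_P)\le C$ for every convex body $P\subset(1+R)\BB$. Consequently
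\begin{equation}\label{CS}
Q(\phi,h_P)^2\le CN(\phi),\qquad N(\phi)\le CN_h(\phi).
\end{equation}

Suppose $k<n$. For $y\in\SS^n$, the restriction of $h$ to $\SS^n\cap y^\perp$ is the support function of $M|y^\perp$. We denote the corresponding objects in $y^\perp$ by $S_j^y$, $Q_y$, $\DD_y$, $N_y$. With positive dimensional constants, and for $j\le n-1$,
\begin{equation}\label{kubota}
S_j(M)=c\int_{\SS^n}S_j^y\,dy,\qquad Q=c'\int_{\SS^n}Q_y\,dy,\qquad Q_y(\phi,1)=c''Q(\phi,|\ell_y|).
\end{equation}
The first two formulas follow from Fubini's theorem and polarization, because the mean of $\s_j$ over the hyperplane restrictions of an $n\times n$ matrix $A$ is $\frac{n-j}n\s_j(A)$. The third is the projection formula for mixed volumes \cite[Section 5.3]{S2}.

\medskip

Finally we recall some nonlinear potential theory. A continuous function $U$ on an open set in $\RR^{n+1}$ is $k$-convex if its mollifications have Hessians in $\overline\Gamma_k$. It then has a Hessian measure $F_k[U]$, which equals $\s_k(D^2U)\,dz$ when $U$ is smooth.

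\begin{theorem}[\cite{TW1,TW2,DL,La,PV}]\label{hess}
Let $\Omega\subset\RR^{n+1}$ be a ball of diameter $d$, and let $U_1,U_2\in C(\overline\Omega)$ be $k$-convex.

{\rm (1)} $F_k$ is weakly continuous under locally uniform convergence. If $F_k[U_1]\ge F_k[U_2]$ in $\Omega$ and $U_1\le U_2$ on $\partial\Omega$, then $U_1\le U_2$ in $\Omega$.

{\rm (2)} If $F_k[U_i]\ge f_i^k\omega$ for a measure $\omega$ and functions $f_i\ge0$, then $F_k[U_1+U_2]\ge(f_1+f_2)^k\omega$.

{\rm (3)} Let $\omega$ be a measure with compact support in $\Omega$, such that $\omega(z+t\BB)\le At^{n+1-k}$ for some $A$ and all $z,t$. Then there is a $k$-convex $U\in C(\overline\Omega)$ with $F_k[U]=\omega$, $U=0$ on $\partial\Omega$, and
\[
0\le-U(z)\le C_n\int_0^{2d}\Big(\frac{\omega(z+t\BB)}{t^{n+1-2k}}\Big)^{\frac1k}\frac{dt}t .
\]
\end{theorem}

Part (1) is from \cite{TW1}. Part (2) follows by expanding $F_k[U_1+U_2]$ and applying the mixed Hessian inequality of Dinew-Lu \cite{DL} to the continuous $k$-subharmonic functions $U_i(\operatorname{Re}\,\cdot)$. In part (3), existence is from \cite{TW1,TW2}. Continuity and the estimate are from \cite{TW1} when $2k>n+1$ and from \cite{La} otherwise; see also \cite{PV} for the global form.

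We extend functions on $\SS^n$ to $\RR^{n+1}\setminus\{0\}$ homogeneously of degree one, and call $w\in C(\SS^n)$ admissible if its extension is $k$-convex. For a measure $\lambda$ on $\SS^n$, let $\hat\lambda=s^{n-k}ds\,d\lambda$ in polar coordinates. By approximation, $F_k[h_K]=\widehat{S_k(K)}$.

\section{A priori estimates for the linearized operator}

\subsection{Two barriers}

The first barrier substitutes for an interior ball.

\begin{lemma}\label{barrier}
Let $K\in\KK(r,R)$. There are $\eta=c_nr\le r/(96n^2)$ and $b\in C^\infty(\SS^n)$ such that
\[
\|b\|_{C^3}\le C,\qquad h_K-b\ge\eta,\qquad W_b-\eta I\in\Gamma_k .
\]
Moreover, at each point $W_b\ge rP-2\eta I$, where $P$ is the orthogonal projection onto some $k$-dimensional subspace of the tangent space.
\end{lemma}

\begin{proof}
Let $K\supset z+r(\BB\cap E)$ with $\dim E=k+1$. Put
\[
e(x)=\big(r^2|P_Ex|^2+\eta^2|P_{E^\perp}x|^2\big)^{1/2},\qquad b=\ell_z+e-2\eta .
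\]
Since $e\le r|P_Ex|+\eta$, we have $h_K-b\ge\eta$. The matrix $W_e(x)$ is positive, and it acts on $E\cap x^\perp$ as multiplication by $r^2/e(x)\ge r$. This gives the last assertion. Finally, $rP-3\eta I\in\Gamma_k$ if $\eta/r$ is small.
\end{proof}

\begin{lemma}\label{potential}
Let $M\subset R\BB$ be a convex body and $0\le\lambda\le S_k(M)$. There is an admissible $w$ with
\[
F_k[w]\ge\hat\lambda,\qquad -C\,\WW^\lambda\le w\le C|\lambda|^{1/k}.
\]
Moreover $c|\lambda|^{1/k}\le\WW^\lambda\le C|\lambda|^{1/n}$, and so $|w|\le C|\lambda|^{1/n}$.
\end{lemma}

\begin{proof}
The lower bound of $\WW^\lambda$ comes from the range $t\ge\pi$. For the upper bound, \eqref{firey} gives
\[
\lambda(B_t(x))\le C|\lambda|^{k/n}t^{(n-k)^2/n}=C|\lambda|^{k/n}t^{n-2k+k^2/n}.
\]

Assume $\lambda\ne0$. Apply Theorem \ref{hess}(3) in $\{|z|<7\}$ to the restriction $\omega$ of $\hat\lambda$ to $\{3\le|z|\le4\}$. For $1\le|z|\le6$ we have $\omega(z+t\BB)\le Ct\,\lambda(B_{Ct}(z/|z|))$. Hence the solution satisfies
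\[
0\le-U(z)\le C\,\WW^\lambda(z/|z|)\qquad\hbox{for }1\le|z|\le6 .
\]
For $|z|\in[1,2]\cup[5,6]$ the distance from $z$ to the support is at least one, so $-U\le C_1|\lambda|^{1/k}$ there.

Fix a smooth $\chi:[1,6]\to[-1,1]$ with $\chi=1$ on $[2,5]$ and $\chi=-1$ near $1$ and $6$. As $k\le n$, the Hessian of $|z|$ lies in the open cone $\Gamma_k$. So $A|z|+2C_1|\lambda|^{1/k}\chi(|z|)$ is $k$-convex for $A=C|\lambda|^{1/k}$. Put $U'=U+2C_1|\lambda|^{1/k}\chi(|z|)$. Define $Y=U'$ for $|z|\in[2,5]$, $Y=\max\{U',0\}$ for $|z|\in[1,2]\cup[5,6]$, and $Y=0$ elsewhere. We have $U'>0$ near $|z|=2,5$ and $U'<0$ near $|z|=1,6$. Thus $Y+A|z|$ is continuous and $k$-convex on $\RR^{n+1}\setminus\{0\}$, with Hessian measure at least $\omega$.

The function
\[
w(z)=\int_0^\infty Y(sz)\frac{ds}{s^2}+A|z|\log12
\]
is homogeneous of degree one and obeys the stated bounds. On the shell $1<|z|<1.1$ it equals
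\[
\int_{1/2}^6\frac{Y(sz)+A|sz|}s\,\frac{ds}s .
\]
The functions $(Y(sz)+A|sz|)/s$ are $k$-convex. For $3\le s\le3.5$, their Hessian measures on the shell are at least $\hat\lambda$. Applying Theorem \ref{hess}(1) and (2) to Riemann sums, we get $F_k[w]\ge(\log\frac76)^k\hat\lambda$. A constant multiple of $w$ has the required properties.
\end{proof}

\subsection{A trace inequality and a Poincar\'e inequality}

\begin{proposition}\label{trace}
Let $M\subset R\BB$ be smooth and let $\psi$ be Lipschitz. For $0\le\lambda\le S_k(M)$,
\begin{equation}\label{sob}
\int\psi^2\,d\lambda\le C(n,R)\,|\lambda|^{1/n}\,\DD(\psi).
\end{equation}
If $M\in\KK(r,R)$, then also
\begin{equation}\label{coerc}
c\,\DD(\psi)\le-Q(\psi,\psi)+C\int\psi^2\,dS_k(M).
\end{equation}
\end{proposition}

\begin{proof}
Write $d\lambda=\theta\s_k\,dx$ with $0\le\theta\le1$. By approximation, we may assume that $\theta$ is continuous and not identically zero. Take $w$ from Lemma \ref{potential}, so that $|w|\le A:=C|\lambda|^{1/n}$. Average $w$ over rotations with a smooth approximate identity. By Theorem \ref{hess}(1) and (2), this gives smooth admissible $w_i$ with $|w_i|\le A$ and $\s_k(W_{w_i})^{1/k}\ge(\theta\s_k)^{1/k}-o(1)$ uniformly. By \eqref{gard}, $\LL w_i\ge0$ and $\LL w_i\ge\theta\s_k-o(1)$. Now \eqref{ground} with $H=2A-w_i$ yields
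\[
\frac1{3A}\int\psi^2\LL w_i\le-Q(\psi,\psi)+2m\int\s_{k-1}\psi^2\le m\,\DD(\psi),
\]
and \eqref{sob} follows.

Next take $H=h-b$, with $b$ from Lemma \ref{barrier}. Then $\eta\le H\le C$, and $\LL H\le k\s_k-\eta m\s_{k-1}$ by \eqref{gard}. So \eqref{ground} gives
\[
c\int\s_{k-1}\psi^2\le-Q(\psi,\psi)+C\int\s_k\psi^2 .
\]
Since $\DD(\psi)=-Q(\psi,\psi)+(m+1)\int\s_{k-1}\psi^2$, we obtain \eqref{coerc}.
\end{proof}

\begin{proposition}\label{poincare}
Let $M\in\KK(r,R)$ be smooth. For every Lipschitz function $\phi$,
\[
\min_{a\in\RR^{n+1}}\DD(\phi-\ell_a)\le C\,N(\phi).
\]
\end{proposition}

\begin{proof}
By density we may take $\phi$ smooth. For $k=1$ we have $\LL=\Delta+n$, and the claim follows by expansion in spherical harmonics. We fix $k\ge2$ and use induction on $n\ge k$.

{\bf Step 1.} The case $n=k$.

Write $\phi=\phi_0+sh$ with $Q(\phi_0,h)=0$. By \eqref{CS}, $s^2\le CN(\phi)$, and hence $-Q(\phi_0,\phi_0)\le CN(\phi)$. Regard $\phi_0$ as a function on $\partial M$ through the Gauss map. It has mean zero there, so it is the normal derivative of a harmonic function $U$ in $M$. Let $\mathrm{II}$ be the second fundamental form of $\partial M$ and $\bar\n$ the tangential gradient. Reilly's formula \cite{Re} gives
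\begin{align*}
\int_M|D^2U|^2&=\int_{\partial M}2\<\bar\n\phi_0,\bar\n U\>-\mathrm{II}(\bar\n U,\bar\n U)-(\operatorname{tr}\mathrm{II})\phi_0^2\\
&\le\int_{\partial M}\mathrm{II}^{-1}(\bar\n\phi_0,\bar\n\phi_0)-(\operatorname{tr}\mathrm{II})\phi_0^2=-Q(\phi_0,\phi_0).
\end{align*}
Let $a$ be the mean of $DU$ over $M$. The trace and Poincar\'e inequalities in the convex domain $M$ have constants depending only on $n,r,R$. Therefore
\[
\int(\phi_0-\ell_a)^2\,dS_n(M)\le\int_{\partial M}|DU-a|^2\le C\int_M|D^2U|^2\le CN(\phi).
\]
The same bound follows for $\phi-\ell_a$, and \eqref{coerc} completes this case.

{\bf Step 2.} Passing to projections.

Let $n>k$. Suppose $M$ contains a ball of radius $r$ parallel to the $(k+1)$-dimensional subspace $E$. The projection of this ball to $y^\perp$ is an ellipsoid with $k$ semiaxes equal to $r$ and one equal to $r\dist(y,E)$. In particular, $Q_y(1,1)\ge c$ for all $y$. By \eqref{kubota} and \eqref{CS}, $Q_y(\phi,1)^2\le CN(\phi)$. Using \eqref{kubota} once more, we get
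\begin{equation}\label{deficit}
\int_{\SS^n}N_y(\phi)\,dy\le CN(\phi)-\frac1{c'}Q(\phi,\phi)\le CN(\phi).
\end{equation}

Let $\tau>0$ be small, to be fixed in Step 4. Constants that also depend on $\tau$ are written $C_\tau$. Put $G=\{y\in\SS^n:\dist(y,E)\ge\tau\}$. For $y\in G$, let $a_y\in y^\perp$ be the minimizer of $a\mapsto\DD_y(\phi-\ell_a)$. It depends continuously on $y$. Since $N_y\ge0$ for every $y$, the induction hypothesis and \eqref{deficit} give
\begin{equation}\label{ay}
\int_G\DD_y(\phi-\ell_{a_y})\,dy\le C_\tau N(\phi).
\end{equation}

{\bf Step 3.} The vectors $a_y$ are close to the projections of a single vector.

Let $P_y$ and $P_{yz}$ be the projections onto $y^\perp$ and $y^\perp\cap z^\perp$. For independent $y,z\in G$, the body $P_{yz}M$ contains a $k$-dimensional ball of radius $\tau r$. Let $\omega_{yz}$ be its $(k-1)$-th area measure in $y^\perp\cap z^\perp$. By \eqref{nondeg} in that space,
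\[
|P_{yz}(a_y-a_z)|^2\le C_\tau\int\big[(\phi-\ell_{a_y})^2+(\phi-\ell_{a_z})^2\big]\,d\omega_{yz}.
\]
By \eqref{kubota} in $y^\perp$, the integral of $\omega_{yz}$ over $z\in\SS^n$ is a constant multiple of $S^y_{k-1}$. So \eqref{ay} implies
\[
\int_G\int_G|P_{yz}(a_y-a_z)|^2\,dy\,dz\le C_\tau N(\phi).
\]
The complement of $G$ has measure at most $C\tau$. For small $\tau$ we can thus choose $z_1,z_2\in G$ with $|\<z_1,z_2\>|\le\frac12$ and
\[
|P_{z_1z_2}(a_{z_1}-a_{z_2})|^2+\sum_{i=1}^2\int_G|P_{yz_i}(a_y-a_{z_i})|^2\,dy\le C_\tau N(\phi).
\]
Let $a=a_{z_1}+sz_1$, with $s$ chosen so that $a-a_{z_2}$ is orthogonal to $P_{z_2}z_1$. Then $P_{z_1}(a-a_{z_1})=0$ and $P_{z_2}(a-a_{z_2})=P_{z_1z_2}(a_{z_1}-a_{z_2})$. Hence
\[
\sum_{i=1}^2\int_G|P_{yz_i}(a_y-a)|^2\,dy\le C_\tau N(\phi).
\]
Let $G'$ be the set of $y\in G$ at distance at least $\tau$ from the plane spanned by $z_1,z_2$. For $y\in G'$, the lines spanned by $P_yz_1$ and $P_yz_2$ make an angle of at least $\tau/2$. So $|P_y\xi|\le C_\tau(|P_{yz_1}\xi|+|P_{yz_2}\xi|)$ for all $\xi$. Also $\DD_y(\ell_\xi)\le C|P_y\xi|^2$. With $\psi=\phi-\ell_a$, we deduce from \eqref{ay} that
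\begin{equation}\label{glued}
\int_{G'}\DD_y(\psi)\,dy\le C_\tau N(\phi).
\end{equation}

{\bf Step 4.} The remaining directions.

The set $\SS^n\setminus G'$ has measure at most $C\tau$. By \eqref{kubota},
\[
S_k(M)=c\int_{G'}S_k^y\,dy+\lambda,\qquad 0\le\lambda\le S_k(M),\quad|\lambda|\le C\tau .
\]
Apply \eqref{sob} to each $S_k^y$ in $y^\perp$ and to $\lambda$ in $\RR^{n+1}$. Together with \eqref{coerc} and \eqref{glued}, this gives
\[
\DD(\psi)\le C_\tau N(\phi)+C\tau^{1/n}\DD(\psi).
\]
The last constant $C$ is independent of $\tau$. Taking $\tau$ small finishes the proof.
\end{proof}

\subsection{Lower bound for the energy}

We first need a Hardy inequality.

\begin{lemma}\label{hardy}
Let $M$ be smooth and $j=\min\{2,n-k\}$. For $x_1\in\SS^n$, $0<t\le1$ and Lipschitz $\psi$,
\[
\int_{B_t(x_1)}\s_{k-1}\psi^2\le C_n\,t^j\,\DD(\psi).
\]
\end{lemma}

\begin{proof}
Put $q=1-\<x,x_1\>$, $d=(2q+t^2)^{1/2}$ and $X=d^{-j}\n q$. We have $\n^2q=(1-q)I$ and $|\n q|^2\le2q\le d^2$. Since $m-j\ge1$ and $j\le2$,
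\[
\operatorname{div}(TX)\ge(m-j-mq)\,d^{-j}\s_{k-1}\ge(d^{-j}-C_n)\s_{k-1},\qquad|X|^2\le C_nd^{-j}.
\]
Multiply the first inequality by $\psi^2$ and integrate by parts. For $A=\int d^{-j}\s_{k-1}\psi^2$ we find $A\le C_n\DD(\psi)+C_n(A\,\DD(\psi))^{1/2}$. The lemma follows, as $d\le2t$ on $B_t(x_1)$.
\end{proof}

\begin{proposition}\label{lower}
Let $\gamma\ge2$, and let $K,L\in\KK(r,R)$ be smooth, with support functions $u,v$. Let $b$ have the properties in Lemma \ref{barrier} for $K$, and put $H=u-b$. If $\ep:=\max(v-u)/H>0$, then
\[
\DD_K\big((v-u-tH)_+\big)\ge c\,\ep^{\gamma+1}\qquad\hbox{for }0\le t\le\ep/2 .
\]
\end{proposition}

\begin{proof}
Note that $\ep\le C$. Let the maximum be attained at $x_0$. We evaluate homogeneous functions at $x_0+y$, where $y\in x_0^\perp$. Let $U(y)$, $Y(y)$, $Z(y)$ be obtained from $(1+\ep)u$, $v$, $b$ by subtracting their tangent affine functions at $y=0$. Then $U$ and $Y$ are convex and nonnegative. The function $\ep H-(v-u)$ is nonnegative and vanishes at $x_0$, so it equals $U-Y-\ep Z$. It follows that
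\begin{equation}\label{UZ}
U\ge\ep Z,\qquad v-u-tH\ge\tfrac12\ep\eta-U+\ep Z .
\end{equation}
Since $D^2Z(0)=W_b(x_0)$, Lemma \ref{barrier} provides a constant $r_0\in[c,\frac14]$ and a projection $P$ of rank $k$ with
\[
Z(y)\ge\tfrac r2|Py|^2-2\eta|y|^2\qquad\hbox{for }|y|\le r_0 .
\]
Consider the convex set $S=\{y:|y|\le r_0,\ U(y)\le\ep\eta r_0^2\}$. It contains the ball of radius $c\ep$ about $0$, because $|DU|\le C$. By \eqref{UZ}, on $S$ we have
\begin{equation}\label{onS}
v-u-tH\ge\frac{\ep\eta}4,\qquad|Py|\le r_0\sqrt{6\eta/r}\le\frac{r_0}{4n}.
\end{equation}

Let $y_0$ be the center of the John ellipsoid of $S$, and let $d_1\le\dots\le d_n$ be its semiaxes. The ellipsoid lies in $S$, and its $n$-fold dilate contains $S$. Let $\Pi$ be the span of the first $k-1$ axes, and put $d=d_k$. The space $\Pi^\perp\subset x_0^\perp$ has dimension $n-k+1$, so it contains a unit vector $e$ with $Pe=e$. Since $y_0\pm de\in S$, we obtain
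\[
c\ep\le d\le\frac{r_0}{4n}.
\]

For $\xi\in\Pi^\perp$ with $|\xi|\le d$, let $q=(y_0+\xi)/4$. Then $|q|\le r_0/4$ and, by convexity, $U(q)\le\ep\eta r_0^2/4$. The slice $S_q=S\cap(q+\Pi)$ has diameter at most $2nd\le r_0/2$. It therefore misses the sphere $|y|=r_0$, and $U=\ep\eta r_0^2$ on its relative boundary. So the gradient of $U|_{S_q}$ covers a ball of radius $c\ep/d$ in $\Pi$. As $D^2U\ge0$,
\[
\int_{S_q}\s_{k-1}(D^2U)\ge\int_{S_q}\det\big(D^2U|_\Pi\big)\ge c\,(\ep/d)^{k-1}.
\]
For $k=1$ the slices are points, and this is trivial.

All the slices lie within distance $3nd$ of $y_0/4$. By interlacing of eigenvalues, $\s_{k-1}(D^2U)\le C\s_{k-1}(W_u)$ at corresponding points. We integrate over $\xi$ and use \eqref{onS}. For $\psi=(v-u-tH)_+$ and some $x_1\in\SS^n$, we get
\[
\int_{B_{3nd}(x_1)}\s_{k-1}(W_u)\,\psi^2\ge c\,\ep^{k+1}d^{\,n-2k+2}.
\]
By Lemma \ref{hardy}, $\DD_K(\psi)\ge c\,\ep^{k+1}d^{\,n-2k+2-j}$. If $n-k\ge2$, the exponent of $d$ is $n-2k$, and the claim follows from $c\ep\le d\le1$. If $n-k\le1$, then $\gamma=k\ge2$, and the exponent of $d$ is $2-k\le0$.
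\end{proof}

\section{Convex solutions}

For two convex bodies $K,L$ we use from now on the notation
\[
u=h_K,\quad v=h_L,\quad\phi=v-u,\quad\alpha=S_k(K),\quad\beta=S_k(L),\quad\Sigma=S_k(K+L),
\]
\[
\EE=\int\phi\,d(\alpha-\beta),\qquad\Theta=|V(K)-V(L)| .
\]
Let $K_s=(1-s)K+sL$, with support function $u_s$. If $K,L\in\KK(r,R)$, then $K_s\in\KK(r/2,R)$. If they are also smooth, then
\begin{equation}\label{path}
\int_0^1Q_{K_s}(\phi,\psi)\,ds=\int\psi\,d(\beta-\alpha),\qquad
\DD_{K+L}\le C\,\DD_{K_s}\ \hbox{ for }\tfrac13\le s\le\tfrac23 .
\end{equation}

\subsection{Energy of the difference}

\begin{proposition}\label{energy}
Let $K,L\in\KK(r,R)$. Then $\EE\ge-C\Theta^2$, and there is $a$ with $|a|\le C$ and
\[
\int(\phi-\ell_a)^2\,d\Sigma\le C(\EE_++\Theta^2).
\]
If $\gamma\ge2$, then also $\max|\phi-\ell_a|^{\gamma+1}\le C(\EE_++\Theta^2)$.
\end{proposition}

\begin{proof}
By weak continuity we may assume that $K,L$ are smooth. The function $\Phi(s)=V(K_s)^{1/(k+1)}$ is concave and lies between $c$ and $C$. Its derivative is
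\[
\Phi'(s)=\Phi(s)^{-k}\int\phi\,dS_k(K_s)=\tfrac1k\Phi(s)^{-k}Q_{K_s}(\phi,u_s).
\]
By concavity,
\[
|\Phi'(s)|\le|\Phi(1)-\Phi(0)|+\Phi'(0)-\Phi'(1)\le C(\EE_++\Theta).
\]
Form $N_{u_s}$ from $Q_{K_s}$. Then \eqref{path} gives
\[
0\le\int_0^1N_{u_s}(\phi)\,ds\le\EE+C(\EE_++\Theta)^2 .
\]
This proves $\EE\ge-C\Theta^2$. As $\EE\le C$, it also gives $N_{u_s}(\phi)\le C(\EE_++\Theta^2)$ for some $s\in[\frac13,\frac23]$. By Proposition \ref{poincare}, \eqref{CS} and \eqref{path}, there is $a$ with
\[
\DD_{K+L}(\phi-\ell_a)\le C(\EE_++\Theta^2).
\]
The $L^2$ bound follows from \eqref{sob}, and then $|a|\le C$ by \eqref{nondeg}. Finally $\DD_K,\DD_L\le\DD_{K+L}$. So the uniform bound follows from Proposition \ref{lower} with $t=0$, applied to $K$ and $L-a$ in both orders.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm2}.}
Here $\Phi(0)=\Phi(1)$. By concavity, $0\le\Phi(s)-\Phi(0)\le2(\Phi(\frac12)-\Phi(0))$ on $[0,1]$. So $P(s)=V(K_s)-V(K)$ satisfies $|P|\le CP(\frac12)$ on $[0,1]$. Since $P$ is a polynomial of degree at most $k+1$,
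\[
(k+1)\EE=P'(0)-P'(1)\le CP(\tfrac12).
\]
Proposition \ref{energy} gives the inequality. Optimality is shown in Section \ref{examples}.\qed

\subsection{$L^2$ estimate for solutions}

\begin{lemma}\label{C0}
If $K$ solves \eqref{CM} and $\mu$ satisfies \eqref{data}, then $K\in\KK(r,R)$, with $r,R$ depending only on $n,p,\Lambda$.
\end{lemma}

\begin{proof}
Let $R_0=\max u=u(e)$. As $K$ contains $0$ and $R_0e$, we have $u\ge R_0\<x,e\>_+$. Since $V(K)=\int u^pd\mu$, condition \eqref{data} and H\"older's inequality give $cR_0^p\le V(K)\le CR_0^p$. For $p=k+1$, the normalization shows that $c\le R_0\le C$. For other $p$, we use $V(K)\le CR_0^{k+1}$ and the bound $V(K)\le CR_0^{(p-1)(k+1)/k}$ from \eqref{mink}. They give $c\le R_0^{k+1-p}\le C$.

Thus $K\subset C\BB$ and $V(K)\ge c$ in all cases. Now $V(K)$ is at most a constant times the product of the $k+1$ largest semiaxes of the John ellipsoid of $K$ in its affine hull. So these semiaxes are bounded below.
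\end{proof}

Let $K,L$ solve \eqref{CM} with data $\mu,\nu$ satisfying \eqref{data}. Put
\[
\zeta=\int_0^1u_s^{p-1}\,ds,\qquad\hbox{so that}\quad\zeta\phi=\frac{v^p-u^p}p,
\]
and define
\[
J=\int\zeta\phi\,d(\mu-\nu),\qquad J_0=\Big|\int u^p\,d(\mu-\nu)\Big|+\Big|\int v^p\,d(\mu-\nu)\Big| .
\]
For $p=1$ we have $\zeta=1$, and $J,J_0$ are invariant under translations of the bodies.

\begin{proposition}\label{L2}
We have $\Theta\le CJ_0$. After translating $L$ by a vector of length at most $C$ in the case $p=1$, we also have
\[
\int\phi^2\,d\Sigma+\int\zeta\phi^2\,d(\mu+\nu)\le C\big(|J|+J_0^2\big).
\]
\end{proposition}

\begin{proof}
By \eqref{mink} and H\"older's inequality,
\[
V(K)^{\frac k{k+1}}V(L)^{\frac1{k+1}}\le\int vu^{p-1}d\mu\le\big(V(L)+J_0\big)^{\frac1p}V(K)^{1-\frac1p}.
\]
Thus $(V(K)/V(L))^{1-p/(k+1)}\le1+CJ_0$. The same holds with $K$ and $L$ exchanged, so $\Theta\le CJ_0$ if $p\ne k+1$. If $p=k+1$, then $\Theta=0$.

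For $p=1$ we have $\EE=J$ and $\mu+\nu\le\Sigma$, and Proposition \ref{energy} finishes the proof. Let $p>1$. Then
\[
J=\EE+\int\phi(\zeta-u^{p-1})\,d\mu+\int\phi(v^{p-1}-\zeta)\,d\nu .
\]
For $x>y\ge0$ we have $x^{p-1}-y^{p-1}\ge\min\{1,p-1\}(x-y)x^{p-2}$. Hence, where $\phi\ne0$, both integrands are at least $c\phi^2\max\{u,v\}^{p-2}\ge c\zeta\phi^2$. It follows that $\EE_+\le|J|$ and, since $\EE\ge-C\Theta^2$, that
\[
\int\zeta\phi^2\,d(\mu+\nu)\le C(|J|+J_0^2).
\]
As $u^{p-1}\le p\zeta$, the same bound holds for $\int\phi^2d\alpha$. By \eqref{nondeg}, the vector $a$ of Proposition \ref{energy} then satisfies $|a|^2\le C(|J|+J_0^2)$. The bound for $\int\phi^2d\Sigma$ follows.
\end{proof}

\subsection{Stability}
\

\noindent{\bf Proof of Theorem \ref{thm1}.}
Let $f_1,f_2\ge0$ be continuous, with $f_1(y)\le f_2(x)$ whenever $\dist(x,y)<\rho$. Applying \eqref{prok} to the superlevel sets of $f_1$ gives
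\begin{equation}\label{layer}
\int f_1\,d\mu\le\int f_2\,d\nu+\delta\max f_1,
\end{equation}
and likewise with $\mu$ and $\nu$ exchanged. Since $u^p$ and $v^p$ are Lipschitz, $|J|\le J_0\le C\min\{1,\rho+\delta\}$. Proposition \ref{L2} yields
\begin{equation}\label{start}
\int\phi^2\,d\Sigma\le C(\rho+\delta).
\end{equation}
For $p=1$ we have translated $L$ here. This is harmless, because the original difference $\phi$ is orthogonal to linear functions, and so
\begin{equation}\label{steiner}
|a|\le C\int_{\SS^n}|\phi-\ell_a|\,dx\qquad\hbox{for all }a .
\end{equation}

By symmetry it suffices to bound $\max\phi$. Let $b$ be the barrier of $K$, and put $H=u-b$ and $\ep=\max\phi/H\le C$. Suppose that $\ep>0$ and
\begin{equation}\label{contra}
\rho\le\theta\ep^2,\qquad\delta\le\theta\ep^\gamma .
\end{equation}
We show that this is impossible for a small constant $\theta$, which proves the theorem. For $0\le t<\ep/2$, put
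\[
\psi_t=(\phi-tH)_+,\qquad A(t)=\Sigma(\{\psi_t>0\}).
\]
Choose smooth bodies $K_i\supset K$ and $L_i\supset L$ converging to $K$ and $L$. Define $\psi_{t,i}$ from them with the same $b$, and let $D(t)=\limsup_i\DD_{K_i+L_i}(\psi_{t,i})$.

{\bf Step 1.} Lower bounds for $D(t)$.

Proposition \ref{lower} gives the first of the inequalities
\begin{equation}\label{Dlow}
D(t)\ge c\,\ep^{\gamma+1},\qquad\int\psi_t^2\,d\Sigma\le CA(t)^{1/n}D(t).
\end{equation}
For the second, apply \eqref{sob} to $\chi S_k(K_i+L_i)$, where $0\le\chi\le1$ is continuous. Let $i\to\infty$, and then let $\chi$ increase to the indicator of the open set $\{\psi_t>0\}$.

{\bf Step 2.} Upper bound for $D(t)$.

For smooth bodies, $Q_{K_s}(\psi_t,\psi_t)=Q_{K_s}(\phi-tH,\psi_t)$. Moreover $Q_{K_s}(H,\psi_t)\le k\int\psi_t\,d\Sigma$, because $W_b\in\Gamma_k$ and $W_u,W_{u_s}\le W_{u+v}$. We integrate \eqref{coerc} for $K_s$ over $s\in[0,1]$, use \eqref{path}, and pass to the limit. Since $\psi_t\le C\ep$, the result is
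\begin{equation}\label{Dup}
c\,D(t)\le\int\psi_t\,d(\alpha-\beta)+C\int(t\psi_t+\psi_t^2)\,d\Sigma\le\int\psi_t\,d(\alpha-\beta)+C\ep^2A(t).
\end{equation}

Let $C_0$ be a Lipschitz constant for both $\psi_t$ and $v$. We claim that
\[
\big(\psi_t(y)-pC_0\rho\big)_+\,v(y)^{p-1}\le\psi_t(x)\,v(x)^{p-1}\qquad\hbox{if }\dist(x,y)<\rho .
\]
This is clear for $p=1$. For $p>1$ we have $\psi_t\le v$. So, if the left side is positive, both $\psi_t(x)/\psi_t(y)$ and $v(x)/v(y)$ are at least $1-C_0\rho/\psi_t(y)$. The claim then follows from Bernoulli's inequality.

On $\{\psi_t>0\}$ we have $u<v$, and hence $\alpha\le v^{p-1}\mu$ there. By \eqref{layer},
\[
\int(\psi_t-pC_0\rho)_+\,d\alpha\le\int\psi_t\,d\beta+C\delta\ep .
\]
Thus $\int\psi_t\,d(\alpha-\beta)\le C\rho A(t)+C\delta\ep$. Together with \eqref{Dup} and \eqref{contra}, this gives $D(t)\le C\ep^2A(t)+C\theta\ep^{\gamma+1}$. For small $\theta$, the last term is absorbed by \eqref{Dlow}, and we arrive at
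\begin{equation}\label{DA}
c\,\ep^{\gamma+1}\le D(t)\le C\ep^2A(t).
\end{equation}

{\bf Step 3.} De Giorgi iteration.

Let $t_j=\frac\ep4-2^{-j}\frac\ep8$ and $A_j=A(t_j)$. On $\{\psi_{t_{j+1}}>0\}$ we have $\psi_{t_j}\ge c\,2^{-j}\ep$. By \eqref{Dlow} and \eqref{DA},
\[
A_{j+1}\le C\,4^jA_j^{1+1/n}.
\]
By \eqref{start}, \eqref{contra} and $\gamma\ge2$, we have $A_0\le C\theta$. For small $\theta$, induction gives $A_j\le4^{-nj}A_0$. This contradicts \eqref{DA} for large $j$. Optimality is shown in Section \ref{examples}.\qed

\medskip

\noindent{\it Proof of Corollary \ref{cor}.}
By Lemma \ref{facts}, the measures $\alpha,\beta$ satisfy \eqref{data} with $\Lambda=\Lambda(n,r,R)$. Let $\xi$ be the $L^2$ norm in the statement. We may assume $\xi\le1$. Put $s=\frac{n+3}2$. On spherical harmonics of even degree $l$, the cosine transform acts by a multiplier of absolute value comparable to $(1+l)^{-s}$; see \cite[Section 3.4]{Gr}. As $\alpha-\beta$ is even, Lemma \ref{facts}(3) gives $\|\alpha-\beta\|_{H^{-s}}\le C\xi$.

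Let $A$ be a Borel set and $0<\rho\le1$. Mollifying the indicator of $A^{\rho/2}$, we obtain a smooth $\chi$ with $\mathbf 1_A\le\chi\le\mathbf 1_{A^\rho}$ and $\|\chi\|_{H^s}\le C\rho^{-s}$. So \eqref{prok} holds for $\alpha,\beta$ and every $\delta>C\rho^{-s}\xi$. Apply Theorem \ref{thm1} with $p=1$ and $\rho=\xi^{2/(\gamma+2s)}$, or let $\rho\to0$ if $\xi=0$.\qed

\section{Examples}\label{examples}

The two numbers $k$ and $n-k$ in the definition of $\gamma$ correspond to a vertex and to a facet.

\begin{proposition}\label{sharp}
Let $p\ge1$. For small $\ep>0$ there are polytopes $\frac12\BB\subset K\subset L\subset C\BB$ whose widths in some direction differ by at least $c\ep$, and for which $\mu=u^{1-p}\alpha$ and $\nu=v^{1-p}\beta$ satisfy
\[
\|\mu-\nu\|_{TV}\le C\ep^\gamma,\qquad V(L)-V(K)\le C\ep^{\gamma+1}.
\]
They can be chosen origin-symmetric. The constants depend only on $n$ and $p$.
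\end{proposition}

\begin{proof}
Suppose $\gamma=k$. Let
\[
L=[-1,1]^{n+1},\qquad K=L\cap\{|z_1+\dots+z_{n+1}|\le n+1-\ep\}.
\]
Up to a constant, the $k$-th area measure of a polytope is a sum over its $k$-faces. Each face contributes its $k$-volume times the $(n-k)$-dimensional measure on its set of unit normals. Every $k$-face of $L$ survives in $K$ with the same normals, on which $u=v$, and it loses volume $O(\ep^k)$. The other $k$-faces of $K$ have volume $O(\ep^k)$. Hence $\|\mu-\nu\|_{TV}\le C\ep^k$ and $\alpha(\{\phi>0\})\le C\ep^k$.

Suppose $\gamma=n-k$. Let $K=[-1,1]^{n+1}$, and let $L$ be the convex hull of $K$ and $\pm(1+\ep)e_{n+1}$. Then $u=v$ outside $B_\ep(\pm e_{n+1})$, so $\mu=\nu$ outside $B_{2\ep}(\pm e_{n+1})$. By \eqref{firey}, $\|\mu-\nu\|_{TV}\le C\ep^{n-k}$ and $\alpha(\{\phi>0\})\le C\ep^{n-k}$.

In both cases $0\le\phi\le C\ep$, and the assertion on widths is clear. By \eqref{mink}, $V(L)-V(K)\le C\int\phi\,d\alpha\le C\ep^{\gamma+1}$.
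\end{proof}

These measures satisfy \eqref{data} uniformly in $\ep$. For $p=k+1$, the normalization dilates $K$ and $L$ by factors whose ratio is $1+O(\ep^{\gamma+1})$, and it leaves $\mu,\nu$ unchanged. So the exponent in \eqref{main} is optimal for every $p\ge1$. With $p=1$ and Lemma \ref{facts}(3), the same examples exclude exponents above $1/\gamma$ in Corollary \ref{cor}.

For Theorem \ref{thm2}, choose $t=1+O(\ep^{\gamma+1})$ with $V(tK)=V(L)$. Then $\frac12(tK+L)\subset tL$, so the left side of the inequality for $tK$ and $L$ is $O(\ep^{\gamma+1})$. The widths still differ by $c\ep$. Hence that exponent is optimal too.

\section{Potential estimate}\label{pot}

There is no maximum principle for the linearized operator on the whole sphere. It is recovered on sets of small area measure.

\begin{proposition}\label{compare}
Let $K\in\KK(r,R)$, let $L$ be any convex body, and let $\lambda'$ be the restriction of $(\alpha^{1/k}-\beta^{1/k})_+^k$ to $\{\phi>0\}$. There is $\tau=\tau(n,r,R)>0$ with the following property. If $t\ge0$ and $\alpha(\{\phi>t\})\le\tau$, then
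\[
\phi\le Ct+C\,\WW^{\lambda'}\qquad\hbox{on }\SS^n .
\]
\end{proposition}

\begin{proof}
Let $A=\{\phi>t\}$, and let $b$ be the barrier of $K$. Since $\lambda'\le\alpha$, Lemma \ref{potential} gives functions $w$ and $w'$ for the measures $\lambda'$ and $\alpha|_A$. We choose $\tau$ so small that $|w'|\le\eta/2$. For $0\le s\le1$, put
\[
U_s=(1-s)(v+w)+s(w'+b).
\]
The function $U_s-s\eta$ is admissible. By Theorem \ref{hess}(2), in the cone over $A$ we have $F_k[v+w]\ge\hat\alpha$, and then
\[
F_k\big[U_s-s\eta|z|\big]\ge\hat\alpha=F_k[u].
\]

We have $U_1\le u-\eta/2$. Let $s\in[0,1)$ be the smallest number with $U_s\le u$ on $\SS^n$. If $s=0$, then $\phi\le-w$ and we are done. Otherwise $U_s(x_0)=u(x_0)$ at some $x_0\in\SS^n$.

We claim that $x_0\notin A$. Suppose not. For small $\theta>0$, the function $s\eta|z|-\theta|z-x_0|^2$ is $k$-convex near $x_0$. Hence $U'=U_s-\theta|z-x_0|^2$ is $k$-convex in a small ball about $x_0$, with $F_k[U']\ge F_k[u]$. But $U'<u$ on the boundary of this ball, and $U'=u$ at its center. This contradicts Theorem \ref{hess}(1).

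So $\phi(x_0)\le t$, and
\[
0=U_s(x_0)-u(x_0)\le(1-s)\big(t+C|\lambda'|^{1/k}\big)-s\eta/2 .
\]
Now $U_s\le u$ gives
\[
\phi+w\le\frac s{1-s}(u-b-w')\le C\big(t+|\lambda'|^{1/k}\big),
\]
and the proposition follows from Lemma \ref{potential}.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm3} for $k\ge2$.}
Let $\omega=\mu+\nu$, and write $\mu=f_1^k\omega$, $\nu=f_2^k\omega$ with $0\le f_i\le1$. On $\{v>u\}$,
\[
u^{\frac{p-1}k}f_1-v^{\frac{p-1}k}f_2\le C|f_1-f_2| .
\]
Hence $\lambda'\le C\lambda$. Applying Proposition \ref{compare} to $K,L$ in both orders, we see that, for every $k\ge1$,
\begin{equation}\label{reduce}
\Sigma(\{|\phi|>t\})\le\tau\quad\Longrightarrow\quad|\phi|\le C_2t+C\,\WW^\lambda ,
\end{equation}
where we may take $C_2\ge1$.

We have $|f_1^k-f_2^k|\le k|f_1-f_2|$. For $k\ge2$, H\"older's inequality gives $\|f_1-f_2\|_{L^2(\omega)}\le C|\lambda|^{1/k}$. Therefore
\[
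J_0\le C|\lambda|^{1/k},\qquad|J|\le C|\lambda|^{1/k}\Big(\int\zeta\phi^2\,d\omega\Big)^{1/2}.
\]
By Proposition \ref{L2}, $\int\phi^2d\Sigma\le C|\lambda|^{2/k}$. So \eqref{reduce} applies with $t=C|\lambda|^{1/k}\le C\min\WW^\lambda$.

For $p=1$, this proves $|\phi-\ell_a|\le C\WW^\lambda$ for some $a$. Since $\int\lambda(B_t(x))\,dx\le Ct^n|\lambda|$, Jensen's inequality gives $\int\WW^\lambda dx\le C|\lambda|^{1/k}$. So $|a|\le C|\lambda|^{1/k}$ by \eqref{steiner}, and the estimate holds for $\phi$ itself.\qed

\medskip

It remains to treat the $L^p$ Christoffel problem, which is the case singled out in \cite{GX}:
\[
\Delta u+nu=u^{p-1}\mu .
\]
Here the energy of $\phi$ need not be of order $|\lambda|^2$, and we truncate.

\medskip

\noindent{\it Proof of Theorem \ref{thm3} for $k=1$.}
For $p=1$ the estimate is the bound for the Green function of $\Delta+n$ \cite{Be}. Let $p>1$. Now $\lambda$ is the variation measure of $\mu-\nu$, we have $\Sigma=\alpha+\beta$, and the forms $Q$ and $\DD$ do not depend on the body. Let $t\ge0$ be the smallest number with $\Sigma(\{|\phi|>t\})\le\tau$. By \eqref{reduce}, it suffices to prove $t\le C|\lambda|$. We may assume $t>0$, so that $\Sigma(\{|\phi|\ge t\})\ge\tau$.

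Let $\psi$ be the truncation of $\phi$ at the levels $\pm C_2t$. By \eqref{reduce}, $|\phi-\psi|\le C\WW^\lambda$. Fubini's theorem and \eqref{firey} then give
\[
\int|\phi-\psi|\,d\Sigma+\int|\phi-\psi|\,dx\le C|\lambda| .
\]
Also $|\int\phi\,d\Sigma|=\Theta\le CJ_0\le C|\lambda|$. Hence $|Q(\psi,u+v)|=|\int\psi\,d\Sigma|\le C|\lambda|$. Next,
\begin{align*}
-Q(\psi,\psi)&=\int\psi\,d(\alpha-\beta)+n\int\psi(\phi-\psi)\,dx\\
&\le-\int\psi\,(v^{p-1}-u^{p-1})\,d\mu+\int\psi\,v^{p-1}\,d(\mu-\nu)+Ct|\lambda|\\
&\le-c\int\psi^2\,d\alpha+Ct|\lambda| .
\end{align*}
Therefore
\[
N_{u+v}(\psi)+c\int\psi^2\,d\alpha\le C\big(t|\lambda|+|\lambda|^2\big).
\]
Approximating $K+L$ by smooth bodies in \eqref{CS}, \eqref{sob} and Proposition \ref{poincare}, we find $a$ with $\int(\psi-\ell_a)^2d\Sigma\le CN_{u+v}(\psi)$. By \eqref{nondeg}, $|a|^2\le C(t|\lambda|+|\lambda|^2)$. It follows that
\[
\tau t^2\le\int\psi^2\,d\Sigma\le C\big(t|\lambda|+|\lambda|^2\big),
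\]
and so $t\le C|\lambda|$.\qed

\medskip

We close with two questions that these results leave open.

\begin{itemize}
\item[(1)] The best exponent in Corollary \ref{cor} lies between $1/(\gamma+n+3)$ and $1/\gamma$. What is its value? The term $\rho^{1/2}$ in Theorem \ref{thm1} has not been shown to be optimal, and any better power of $\rho$ would narrow this gap.

\item[(2)] Convexity enters through the projections in Proposition \ref{poincare} and the slices in Proposition \ref{lower}. Does Theorem \ref{thm3} hold for admissible solutions that are not convex?
\end{itemize}

\end{document}
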